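\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\z}{\zeta}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\wt}{\widetilde}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Beurling--Malliavin theorems in Denjoy domains]{The Beurling--Malliavin theorems in Denjoy domains and the mean type in de Branges chains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Entire functions of bounded characteristic in a Denjoy domain $\C\setminus E$ form an analog of the Cartwright class, with the Martin function in the role of $|\Im z|$. We extend both theorems of Beurling and Malliavin to this class. The multiplier theorem holds for every Dirichlet regular $E$ with a subharmonic multiplier. The multiplier can be taken entire under a mild continuity condition, which cannot be dropped. The density theorem holds for every uniformly perfect $E$. Neither the Widom condition nor positive length is assumed. As an application we confirm, for a wide class of measures, a suggestion of Volberg and Yuditskii: the type with respect to the Martin function parametrizes the de Branges chain, up to steps of bounded finite dimension. This identifies local scaling limits of Christoffel--Darboux kernels of Ahlfors regular measures, the Cantor measure among them.
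\end{abstract}

\maketitle

\section{Introduction and Motivation}
\label{Intro}

An entire function is in the Cartwright class if it has bounded characteristic in both half-planes. The central facts about this class are two theorems of Beurling and Malliavin \cite{BM1}, \cite{BM2}. The first says that each such function becomes bounded on $\R$ after multiplication by a suitable function of arbitrarily small exponential type. The second computes the type needed to vanish on a given sequence.

Exponential type is also the basic parameter along a chain of de Branges spaces \cite{dB}. However, for spectral measures on thin sets it may vanish on the whole chain. Volberg and Yuditskii \cite{VY} suggested that growth relative to the Martin function of a Denjoy domain could replace it, and studied the corresponding classes of entire functions. Here we build the Beurling--Malliavin theory for these classes and apply it to their suggestion.

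Let $E\subset\R$ be closed and unbounded, and let $\Omega=\C\setminus E$. We assume that $\infty$ and all points of $E$ are Dirichlet regular. The case $E=\R$ is allowed. A function $u$ is called symmetric if $u(\bar z)=u(z)$. There is a unique symmetric positive harmonic function $M$ in $\Omega$ that vanishes continuously on $E$ and satisfies $M(i)=1$, see \cite{An}, \cite{Be}. This is the {\it Martin function}. Extended by zero, it is subharmonic in $\C$. We write
$$
m=\frac1{2\pi}\Delta M,\qquad \br z=2+|z|,
$$
and denote by $\omega$ the harmonic measure of $\Omega$ at the point $i$.

{\bf Definition.} A subharmonic function $u$ in $\C$ belongs to $S_E$ if $u^+$ has a harmonic majorant in $\Omega$. Its {\it mean type} is
$$
\tau(u)=\limsup_{y\to\pm\infty}\frac{u^+(iy)}{M(iy)}\,.
$$
The class $B_E(h)$ consists of $0$ and the entire functions $f$ with $\log|f|\in S_E$ and $\tau(\log|f|)\le h$.

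The condition $\log|f|\in S_E$ means that $f$ has bounded characteristic in $\Omega$. Thus these are the classes of \cite{VY}, with the type measured on the imaginary axis. For $E=\R$ we have $M=|\Im z|$ and $dm=dx/\pi$, and we recover the Cartwright class and the exponential type.

\subsection{Multipliers}

{\bf Question 1.} Can a function of bounded characteristic in $\Omega$ be made bounded on $E$ at an arbitrarily small cost in mean type?

The classical theorem does not answer this. If $M(iy)=o(y)$, a multiplier of positive exponential type has infinite mean type. The universal covering does not help either. It forgets that our functions continue across $E$, and by \cite{VY} the lifting of $M$ may be generated by a singular continuous measure. Nevertheless, on the level of subharmonic functions the answer is always positive.

\begin{thm}[multiplier theorem]
\label{mult}
For every $u\in S_E$ and $\e>0$ there is a subharmonic function $v$ in $\C$ such that $v(i)\ge0$ and
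$$
v\le \e M,\qquad u+v\le(\tau(u)+\e)M+\mathrm{const}\qquad\text{in }\C.
$$
\end{thm}

{\bf Definition.} The set $E$ is {\it tempered} if for some positive integer $N$
\begin{equation}
\label{temp}
M(x+i\br x^{-N})\le N,\qquad x\in E.
\end{equation}
It is {\it uniformly perfect} if for some $c>0$ it meets $\{t: cr\le|t-x|\le r\}$ for all $x\in E$ and $r>0$.

Uniformly perfect sets are tempered, see \eqref{hold} below. They may have arbitrarily small Hausdorff dimension.

\begin{thm}
\label{ent}
Let $E$ be tempered, $u\in S_E$, $\e>0$. There is an entire function $F\not\equiv0$ such that
$$
|F|\le e^{\e M},\qquad |F|e^{u}\le e^{(\tau(u)+\e)M}\qquad\text{in }\C.
$$
In particular, for each $f\in B_E(h)$ there is a nonzero $F\in B_E(\e)$ such that $F$ and $fF$ are bounded on $E$. There is a regular set $E$, not tempered, for which this fails for $f(z)=z$.
\end{thm}

The familiar version with a Lipschitz weight takes the following form.

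\begin{cor}
\label{lip}
Let $W\ge0$ be a function on $E$ such that
$$
|W(x)-W(t)|\le L\,M(x+i|x-t|),\quad x,t\in E,\qquad \int_E W\,d\omega<\infty.
$$
For every $\e>0$ there is a subharmonic $v\not\equiv-\infty$ with $v\le\e M$ in $\C$ and $v\le -W$ on $E$. If $E$ is tempered, one can take $v=\log|F|$ with $F$ entire.
\end{cor}

\subsection{Zeros}

{\bf Question 2.} What mean type is needed to vanish on a given sequence $\Lambda\subset E$?

We assume that $\Lambda$ has no finite accumulation points, and we allow multiplicities.

{\bf Definition.} For a bounded interval $I$ let $I^*$ be the smallest interval $[-R,R]$ containing it. A family of disjoint bounded intervals $I_n$ is {\it long} if
$$
\sum_n\Big(\frac{m(I_n)}{1+m(I_n^*)}\Big)^2=\infty .
$$
The {\it density} $d_E(\Lambda)$ is the supremum of those $d\ge0$ for which there is a long family with $\#(\Lambda\cap I_n)\ge d\,m(I_n)$ for all $n$.

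\begin{thm}[density theorem]
\label{dens}
Let $E$ be uniformly perfect and $\Lambda\subset E$. If $h>d_E(\Lambda)$, there is an entire function $f\not\equiv0$ that vanishes on $\Lambda$ and satisfies $|f|\le e^{hM}$. If $h<d_E(\Lambda)$, no nonzero function in $B_E(h)$ vanishes on $\Lambda$.
\end{thm}

For $E=\R$, Theorems \ref{ent} and \ref{dens} are the theorems of Beurling and Malliavin (the second for real sequences). We do not use these in the proofs. The closest earlier extension known to us is that of Makarov and Poltoratski \cite{MP}, who replace $e^{iz}$ by inner functions whose argument has a derivative of power growth. There the domain is still the half-plane. Here both $m$ and $\omega$ may be singular.

\subsection{De Branges chains}

Let $\mu$ be a positive measure on $\R$ with $\int\br x^{-2}d\mu<\infty$. Put $f^\#(z)=\overline{f(\bar z)}$ and $R_wf(z)=(f(z)-f(w))/(z-w)$.

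{\bf Definition.} The {\it chain of $\mu$} consists of all nonzero Hilbert spaces of entire functions that carry the norm of $L^2(\mu)$, have continuous point evaluations, and are invariant under $f\mapsto f^\#$ and all $R_w$.

These are the regular de Branges subspaces of $L^2(\mu)$, that is, the spaces of the canonical system with spectral measure $\mu$. By the ordering theorem \cite[Theorem 35]{dB} they are totally ordered by inclusion. The suggestion of \cite{VY} amounts to the following.

{\bf Question 3.} Does the mean type in $\C\setminus\supp\mu$ tell the members of the chain apart?

A positive answer is known for periodic and almost periodic reflectionless systems whose resolvent set is a Widom domain with the Direct Cauchy Theorem \cite{Yu}, \cite{BLY}. The first singular example was found recently by Eichinger, Kheifets, Luki\'c and Yuditskii \cite{EKLY}. It is the chain attached to a fixed point of a quadratic polynomial with real Julia set, and its analysis rests on the iteration. They also point out the obstruction, which they call a chimera: a whole piece of a chain may be invisible to the mean type. Our next result shows that a power lower bound on $\mu$ leaves room only for finite dimensional pieces of this kind.

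For $h\ge0$ put
$$
\cH_h=B_E(h)\cap L^2(\mu),\qquad \cH_{h-}=\operatorname{clos}\bigcup_{h'<h}\cH_{h'},\qquad \cH_{0-}=\{0\}.
$$

\begin{thm}[grading by mean type]
\label{grad}
Let $E=\supp\mu$ satisfy \eqref{temp}, and suppose that
\begin{equation}
\label{low}
\int\frac{d\mu}{\br x^{2}}<\infty,\qquad \mu((x-r,x+r))\ge c\Big(\frac r{\br x}\Big)^N,\quad x\in E,\ 0<r\le1 .
\end{equation}
There is an integer $n$, depending only on $N$, with the following properties.
\begin{itemize}
\item[1)] For every $h>0$ the space $\cH_h$ belongs to the chain of $\mu$, and its reproducing kernel satisfies
\begin{equation}
\label{ker}
C_h^{-1}\br z^{-n}e^{2hM(z)}\le\cK_h(z,z)\le C_h\br z^{n}e^{2hM(z)},\qquad z\in\C.
\end{equation}
The same holds for $\cH_{h-}$ and its kernel $\cK_{h-}$.
\item[2)] Every member $\cH$ of the chain satisfies $\cH_{h-}\subset\cH\subset\cH_h$ for exactly one $h\ge0$.
\item[3)] $\dim(\cH_h\ominus\cH_{h-})\le n+1$ for all $h$, and $\cH_h=\cH_{h-}$ for all but countably many $h$.
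\end{itemize}
\end{thm}

Finite dimensional steps in a chain correspond to indivisible intervals of the canonical system. So the mean type runs through all of $(0,\infty)$, and it can stay constant only along a bounded number of consecutive indivisible intervals. Such intervals do occur under \eqref{low}, see the end of Section \ref{chain}. For the exponential type, results of this kind were proved by Belov and Borichev \cite{BB}, for measures on $\mathbb Z$ and for certain smooth weights.

In Section \ref{poly} we deduce that the degree of orthogonal polynomials turns into the mean type under rescaling (Theorem \ref{cd}). For the Cantor measure, \cite{EKLY} obtained a limit cycle of Christoffel--Darboux kernels at rational points, at a scale defined by the kernels themselves. The relation of that scale to the degree was found there for the quadratic model. Theorem \ref{cd} gives such a relation for every Ahlfors regular measure at every point.

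\subsection{The method}

We pass to a dual problem for Jensen measures, as Khabibullin \cite{Kh} did in the classical case. The dual estimate \eqref{main} has the shape of Koosis' harmonic estimate in slit regions \cite{Ko}, and the use of Dirichlet integrals goes back to \cite{BM1}. The classical proofs obtain these integrals from explicit formulas on the line, which are not available for a general $E$. We instead cut the two functions involved by multiples of the Martin function and of Green's function. What remains lives on a set of small area, and its Dirichlet integral is controlled by an inequality in which $E$ does not appear (Lemma \ref{energy}). The passage to entire functions uses $L^2$ estimates for $\bar\partial$, as in Cohen's work \cite{Co}.

\section{Comparison of symmetric harmonic functions}
\label{compar}

We write $D(x,r)$ for an open disc, $D_R=D(0,R)$, and $\bar p(x,r)$ for the area mean of $p$ over $D(x,r)$. The harmonic measure of $\Omega$ at $z$ is $\omega(\cdot,z)$, and $PW(z)=\int_EW\,d\omega(\cdot,z)$. Positive constants $c,C$ may depend on $E$.

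We use some standard properties of $M$, see \cite{EYu}. As a function of $y>0$, $M(x+iy)$ increases to infinity, while $M(x+iy)/y$ does not increase. The measure $m$ has no atoms. Regularity of $\infty$ gives $m(\R)=\infty$ and $\log y=o(M(iy))$.

The first lemma is a form of the boundary Harnack principle for Denjoy domains \cite{An}, \cite{Be}. It holds for any closed $E\subset\R$, with absolute constants.

\begin{lem}
\label{bhp}
Let $x\in\R$, and let $p,H\ge0$ be symmetric in $D(x,8r)$. Suppose that $p$ is superharmonic off $E$, and that $H$ is continuous, harmonic off $E$, and zero on $E$. Then
\begin{gather}
\bar p(x,r)\le Cp(x+ir),\qquad \bar H(x,r)\asymp\sup_{D(x,4r)}H\asymp H(x+ir),\label{carl}\\
\bar p(x,r)\,H(z)\le C\,H(x+ir)\,p(z),\qquad z\in D(x,r)\setminus E.\label{cmp}
\end{gather}
\end{lem}

\begin{proof}
A nonnegative superharmonic function in a half-disc satisfies the weak Harnack inequality up to the diameter. (By the Riesz representation it suffices to check this for the Green and Poisson kernels.) Thus
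\begin{equation}
\label{wh}
\bar p(x,5r)\le Cp(\z),\qquad \z\in D(x,5r),\ |\Im\z|\ge r.
\end{equation}
The same holds for $H$, which is subharmonic in the whole disc. Together with Harnack's inequality this gives \eqref{carl}.

Let $A=\sup_{D(x,4r)}H>0$. In the rectangle $|\Re(\z-z)|<2r$, $|\Im\z|<r$ consider the harmonic polynomial $q(\z)=(\Im\z)^2-(\Re(\z-z))^2$. The function $H/A+q/(3r^2)$ is nonpositive on $E$ and on the vertical sides. On the horizontal sides it is at most $4/3$, hence at most $Cp/\bar p(x,r)$ by \eqref{wh}. By the maximum principle the last bound holds at $z$. Since $q(z)\ge0$, we get \eqref{cmp}.
\end{proof}

We record two consequences for a symmetric superharmonic $p\ge0$ in $\Omega$. First apply \eqref{cmp} with $\R$ in place of $E$ and $H=|\Im z|$. We get $p(z)\ge c\,\bar p(0,R)|\Im z|/R$ in $D_R$. Discard the strip $|\Im z|<\theta R$, use Chebyshev's inequality, and optimize in $\theta$. For any measurable $q\ge0$ this gives
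\begin{equation}
\label{area}
\area\{z\in D_R: q(z)>p(z)\}\le CR^2\Big(\frac{\bar q(0,R)}{\bar p(0,R)}\Big)^{1/2}.
\end{equation}
Next, \eqref{cmp} with $H=M$ shows that if $p$ majorizes no positive multiple of $M$, then
\begin{equation}
\label{small}
\bar p(0,R)=o(M(iR)),\qquad R\to\infty .
\end{equation}
This applies to $p=PW$ with $0\le W\in L^1(\omega)$; compare \cite[Theorem 2]{VY}. Indeed, let $P_RW$ solve the Dirichlet problem in $D_R\setminus E$ with data $W$ on $E$ and $0$ on the circle. If $cM\le PW$, then $cM+P_RW\le PW$ by the maximum principle. This is impossible, since $P_RW\to PW$.

Let $G_\Omega$ be Green's function of $\Omega$, extended by zero to $E$. Put
$$
G(z)=\frac{G_\Omega(z,i)+G_\Omega(z,-i)}2,\qquad \vf(t)=\frac{G(it)}{M(it)}\quad(t\ge2),
$$
and $\vf(t)=\vf(2)$ for $0\le t\le2$. We write $\vf(z)$ for $\vf(|z|)$. Away from $\pm i$ we have $\Delta G=2\pi\omega$.

\begin{lem}
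\label{green}
We have $|t\vf'(t)|\le C\vf(t)$, $G\ge c\,\vf M$ everywhere, and $G\le C\vf M$ outside the discs $D(\pm i,1/2)$. Moreover,
\begin{equation}
\label{om}
d\omega\asymp\vf\,dm,\qquad \omega(\cdot,iR)\le C\,G(iR)\,m\quad(R\ge2).
\end{equation}
\end{lem}

\begin{proof}
The bound for $\vf'$ is Harnack's inequality. For $R\ge20$ apply Lemma \ref{bhp} to $G$ and $M$, in both orders, with $x=\pm R$ and $r=R/10$. With Harnack's inequality on the rest of the circle $|z|=R$, we get $G\asymp\vf M$ on this circle. In $D_{20}$ we do the same with finitely many small discs.

If $H_1\le H_2$ are harmonic off $E$ and vanish continuously on $E$, then $H_2-H_1$ is subharmonic, so $\Delta H_1\le\Delta H_2$. This gives $d\omega\asymp\vf\,dm$.

Finally, let $R\ge16$ and $H=G_\Omega(\cdot,iR)+G_\Omega(\cdot,-iR)$. By Lemma \ref{bhp} the ratio $H/M$ is comparable in $D_{R/8}$ to its value at $i$. That is,
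\begin{equation}
\label{HM}
H\asymp G(iR)\,M\quad\text{in }D_{R/8}.
\end{equation}
Harnack's inequality carries the upper bound to the boundaries of $D(\pm iR,R/2)$. The maximum principle extends it to the exterior of these discs, where $H$ is bounded. Comparing the Riesz measures on $E$, we obtain the last claim. For $2\le R\le16$ it follows by Harnack's inequality.
\end{proof}

The function $\frac12\log|z^2+1|+G(z)$ is harmonic in $\Omega$ and equals $\log\br z+O(1)$. Hence
\begin{equation}
\label{log}
\log\br z\in S_E,\qquad\tau(\log\br z)=0,\qquad P(\log\br\cdot)(z)\le\log\br z+C.
\end{equation}

\begin{lem}
\label{krein}
A subharmonic function $u$ in $\C$ belongs to $S_E$ if and only if $u(z)\le CM(i\br z)$ and $\int u^+d\omega<\infty$. In this case
$$
u\le\tau(u)M+P(u^+)\quad\text{in }\Omega.
$$
\end{lem}

\begin{proof}
Replacing $u$ by $\max(u(z),u(\bar z),0)$, we may assume that $u\ge0$ is symmetric. Let $p$ be a symmetric harmonic majorant of $u$. By \eqref{cmp} at $z=i$, for $R\ge1$,
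$$
\sup_{D_R}u\le C\bar p(0,2R)\le Cp(i)M(iR).
$$
The Poisson--Jensen formula in $D_R\setminus E$ gives $P_Ru\le p$, and so $\int u\,d\omega<\infty$.

Conversely, assume these two conditions. By \eqref{cmp}, the harmonic measure of the circle in $D_R\setminus E$ is at most $CM(z)/M(iR)$ for $z\in D_{R/8}$. Letting $R\to\infty$, we get $u\le Pu+aM$ for some $a$. Take the least such $a$. Since $u\ge0$ and $Pu(iy)=o(M(iy))$ by \eqref{small}, we have $0\le\tau(u)\le a$.

The superharmonic function $p=Pu+aM-u$ satisfies \eqref{small} by the choice of $a$. If $\tau(u)<a$, then $p(iy)\ge cM(iy)$ for large $y$. The minimum principle then gives $p\ge c'M(iR)$ in $D(iR,R/2)$ for large $R$, which contradicts \eqref{small}.
\end{proof}

\section{Functions supported on a set of small area. The proof of Theorem \ref{mult}}
\label{proof1}

Let $\cD$ be the class of functions in $\C$ that are locally differences of bounded subharmonic functions. They have locally square integrable gradients, and
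$$
\int\psi w_1\,\Delta w_2=-\int\nabla(\psi w_1)\cdot\nabla w_2\,dA
$$
for $w_1,w_2\in\cD$ and compactly supported Lipschitz $\psi$.

\begin{lem}
\label{energy}
For every $L$ there is $\delta>0$ with the following property. Let $\rho=\rho(|z|)>0$ be locally Lipschitz and constant for $|z|\le R_0$, with $|t\rho'(t)|\le L\rho(t)$. Let $w\in\cD$ satisfy $0\le w\le C\br z$ and $\Delta w\ge-\sigma$, where $\sigma$ is a positive measure. If
$$
\area\{z\in D_R:w>0\}\le\delta R^2\quad\text{for all }R\ge R_0,
$$
then
$$
\int\rho|\nabla w|^2dA\le2\int\rho w\,d\sigma.
$$
\end{lem}

\begin{proof}
Let $R\ge R_0$ and $U=\{R<|z|<2R\}$. For small $\delta$ the function $w$ vanishes on at least half of $U$. By the inequalities of H\"older and Poincar\'e--Sobolev,
\begin{equation}
\label{poin}
\int_Uw^2dA\le2\sqrt\delta\,R\,\|w\|_{L^4(U)}^2\le C\sqrt\delta\,R^2\int_U|\nabla w|^2dA.
\end{equation}
We may assume that $\int\rho w\,d\sigma<\infty$. For $T,S\ge R_0$ put $\rho_T=\rho\min(1,(T/|z|)^{L+3})$, and let $\eta$ be a standard cutoff equal to $1$ in $D_S$ and to $0$ outside $D_{2S}$. Integrating $\eta^2\rho_Tw$ against $\Delta w$, we find
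\begin{align*}
\int\eta^2\rho_T|\nabla w|^2dA&\le\int\rho w\,d\sigma+\int w|\nabla w|\,|\nabla(\eta^2\rho_T)|\,dA\\
&\le\int\rho w\,d\sigma+\frac14\int\eta^2\rho_T|\nabla w|^2dA+C_L\int_{|z|>R_0}\frac{\rho_Tw^2}{|z|^2}\,dA.
\end{align*}
The last integrand is $O(|z|^{-3})$. Letting $S\to\infty$, we see that $X=\int\rho_T|\nabla w|^2dA$ is finite. Now \eqref{poin} on dyadic annuli gives
$$
\tfrac34X\le\int\rho w\,d\sigma+C_L'\sqrt\delta\,X.
$$
Choose $\delta$ with $C_L'\sqrt\delta\le1/4$ and let $T\to\infty$.
\end{proof}

A compactly supported probability measure $\nu_0$ is a Jensen measure for the point $i$ if $s(i)\le\int s\,d\nu_0$ for all subharmonic $s$ in $\C$. By a {\it symmetric Jensen measure} we mean the average $\nu$ of such a measure and its reflection in $\R$. Its potential
$$
g(z)=\int\log|z-\z|\,d\nu(\z)-\frac12\log|z^2+1|
$$
is symmetric, nonnegative, compactly supported, and subharmonic away from $\pm i$. If $s$ is symmetric, and is either in $\cD$ or subharmonic and finite at $i$, the Riesz decomposition gives
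\begin{equation}
\label{pj}
\int s\,d\nu=s(i)+\frac1{2\pi}\int g\,\Delta s.
\end{equation}
In particular,
$$
Y:=\int M\,d\nu=1+\int g\,dm .
$$

\begin{lem}
\label{dual}
Let $\Phi:\C\to(-\infty,\infty]$ be symmetric, lower semicontinuous, and locally bounded off a set without finite accumulation points. Suppose that $\int\Phi\,d\nu\ge\beta$ for all symmetric Jensen measures. Then there is a subharmonic $v$ in $\C$ with $v(i)\ge\beta$ and $v\le\Phi$ almost everywhere.
\end{lem}

\begin{proof}
Edwards' duality theorem \cite{Ed} says the following. The supremum of $v(i)$ over continuous subharmonic $v$ with $v\le\Phi$ on $\overline{D_R}$ equals the infimum of $\int\Phi\,d\nu_0$ over Jensen measures on $\overline{D_R}$. So there are subharmonic $v_R$ with $v_R\le\Phi$ on $\overline{D_R}$ and $v_R(i)\ge\beta-1/R$. By the maximum principle they are locally uniformly bounded above as $R\to\infty$. A subsequence converges in $L^1_{loc}$ to a subharmonic $v$, and $v(i)\ge\limsup v_R(i)$ along this subsequence.
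\end{proof}

\begin{lem}
\label{cut}
There are constants $C_1\ge1$ and $C_2$, depending only on $E$, with the following property. For every symmetric Jensen measure and $K=C_1Y$, the function $\wt g=(g-KG)^+$ vanishes near $\pm i$, belongs to $\cD$, and satisfies
$$
\int\vf^{-1}|\nabla\wt g|^2dA\le C_2Y^2 .
$$
\end{lem}

\begin{proof}
The function $g-G$ is subharmonic and bounded above in $\Omega$, so $g\le G+Pg$. By \eqref{carl} and \eqref{om}, for $R\ge2$,
$$
\overline{Pg}(0,R)\le C\,Pg(iR)\le CYG(iR)\le CY\bar G(0,R).
$$
Hence $\bar g(0,R)\le CY\bar G(0,R)$, and \eqref{area} gives
$$
\area\{z\in D_R:\wt g>0\}\le CC_1^{-1/2}R^2,\qquad R\ge2.
$$
Also $Pg\le CY$ near $\pm i$, so $\wt g$ vanishes there if $C_1$ is large. Away from $\pm i$ we have $\wt g=\max(g,KG)-KG$. Thus $\wt g\in\cD$ and $\Delta\wt g\ge-2\pi K\omega$. For large $C_1$, Lemma \ref{energy} applies with $\rho=1/\vf$ and $R_0=2$. It yields
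$$
\int\vf^{-1}|\nabla\wt g|^2dA\le4\pi K\int g\,\vf^{-1}d\omega\le CK\int g\,dm\le C_2Y^2 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
As before, we may assume that $u\ge0$ is symmetric. Let $b=\tau(u)+\e/2$. For large $T$ put
$$
w=(u-bM-T)^+,\qquad J=\int(u-T)^+d\omega .
$$
Then $J\to0$ as $T\to\infty$. Since $w=\max(u-T,bM)-bM$, we have $w\in\cD$ and $\Delta w\ge-2\pi b\,m$.

By Lemma \ref{krein}, $w\le C\br z$, and $w\le P((u-T)^+)$ in $\Omega$. As $w\ge0$ is subharmonic in $\Omega$, the Riesz decomposition gives
\begin{equation}
\label{w1}
w(i)+\frac1{2\pi}\int_\Omega G\,\Delta w\le J.
\end{equation}
By the same lemma, $Pu>\e M/2$ at the points of $\Omega$ where $w>0$. By \eqref{area} and \eqref{small}, the area of this set in $D_R$ is $o(R^2)$, uniformly in $T$. Moreover, $w$ vanishes on any given disc when $T$ is large. So for large $T$ Lemma \ref{energy} applies with $\rho=\vf$ and $R_0=2$, and gives
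\begin{equation}
\label{w2}
\int\vf|\nabla w|^2dA\le4\pi b\int\vf w\,dm\le CbJ .
\end{equation}

Let $\nu$ be a symmetric Jensen measure. In \eqref{pj} write $g=\min(g,KG)+\wt g$. The first term vanishes on $E$, and $\Delta w\ge0$ in $\Omega$. Therefore
$$
\int w\,d\nu\le w(i)+\frac K{2\pi}\int_\Omega G\,\Delta w-\frac1{2\pi}\int\nabla\wt g\cdot\nabla w\,dA .
$$
By \eqref{w1}, \eqref{w2}, Lemma \ref{cut} and the Cauchy--Schwarz inequality,
\begin{equation}
\label{main}
\int w\,d\nu\le C\big(J+\sqrt{bJ}\,\big)\int M\,d\nu ,
\end{equation}
where $C$ depends only on $E$.

Fix $T$ so large that the factor on the right is at most $\e/2$. Lemma \ref{dual} with $\Phi=\e M/2-w$ gives a subharmonic $v$ with $v(i)\ge0$ and $v\le\e M/2-w$ almost everywhere. Thus $v\le\e M$ and $u+v\le(\tau(u)+\e)M+T$ almost everywhere. The left sides are subharmonic and the right sides are continuous, so both inequalities hold everywhere.
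\end{proof}

\section{Entire multipliers, and a domain without them. The proof of Theorem \ref{ent}}
\label{proof2}

We use the Ohsawa--Takegoshi theorem in the following form \cite{Oh}. If $v$ is subharmonic in $\C$ and $v(z_0)>-\infty$, there is an entire function $F$ such that
\begin{equation}
\label{ot}
F(z_0)=e^{v(z_0)},\qquad\int\frac{|F|^2e^{-2v}}{(1+|z-z_0|^2)^2}\,dA\le C,
\end{equation}
with an absolute constant $C$.

\begin{lem}
\label{atom}
Assume \eqref{temp} and put $n_0=N+3$. Let $F$ satisfy \eqref{ot}. If $s$ is subharmonic and $s+v\le bM-k\log\br z$, where $b,k\ge0$, then
$$
|F(z)|e^{s(z)}\le C\br{z_0}^2\br z^{n_0-k}e^{bM(z)} .
$$
Here $C$ depends only on $E$, $k$ and an upper bound for $b$.
\end{lem}

\begin{proof}
Let $U=D(z,c\br z^{-N-1})$ with $c$ small. We claim that $M\le M(z)+C$ in $U$. If $\dist(z,E)\le c\br z^{-N}$, then $M$ is bounded in $U$ by \eqref{temp} and \eqref{carl}. Otherwise Harnack's inequality gives $M\le(1+C/\br z)M(z)$ in $U$, and $M(z)\le C\br z$.

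Now estimate the subharmonic function $|F|^2e^{2s}=|F|^2e^{-2v}e^{2(s+v)}$ at $z$ by its mean over $U$, and use \eqref{ot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ent}]
Apply Theorem \ref{mult}, with $\e/2$, to $u$ and to $n_0\log\br z$. Add the two multipliers and subtract a constant. We get $v$ with $v(i)>-\infty$ and
$$
v\le\e M-n_0\log\br z,\qquad u+v\le(\tau(u)+\e)M-n_0\log\br z .
$$
Take $F$ from \eqref{ot} with $z_0=i$, and apply Lemma \ref{atom} with $s=0$ and with $s=u$. A constant multiple of $F$ has the required properties.

For the example let $E=(-\infty,0]\cup\bigcup_{j\ge1}[j,j+\delta_j]$ and $M_0=\Re\sqrt z$. Choose $\delta_j>0$ so small that $PM_0(i)<M_0(i)$. This is possible because the harmonic measure of $[j,j+\delta_j]$ tends to zero with $\delta_j$, uniformly in the other intervals. Then $M_0-PM_0$ is a positive multiple of $M$, so $M(iy)=O(\sqrt y)$. By Lemma \ref{krein}, every function in $B_E(h)$ has zero exponential type. If such a function is bounded on $E\supset\mathbb Z$, it is constant by P\'olya's theorem. Hence $F\in B_E(\e)$ and $zF$ can both be bounded on $E$ only if $F=0$.
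\end{proof}

\begin{proof}[Proof of Corollary \ref{lip}]
By Theorems \ref{mult} and \ref{ent} it suffices to find $u\in S_E$ with $u\ge W$ on $E$. We may assume that $L=1/8$ and $W\not\equiv0$.

For $x\in E$ with $W(x)>0$ define $r=r(x)$ by $M(x+ir)=W(x)$. Put
$$
u_x(z)=\max\Big\{AM(z),\ W(x)\Big(1+\frac{(\Im z)^2-(\Re z-x)^2}{r^2}\Big)\Big\}
$$
in the rectangle $|\Re z-x|<2r$, $|\Im z|<r$, and $u_x=AM$ outside it. The second entry is harmonic, at most $2W(x)$ in the rectangle, and negative on the vertical sides. On the horizontal sides $AM\ge2W(x)$ if $A$ is a large absolute constant. So $u_x$ is subharmonic, and $u_x(x)=W(x)$.

If $t\in E$ and $u_x(t)>0$, then $|t-x|<r$. Hence $|W(x)-W(t)|\le W(x)/8$ and $u_x(t)\le W(x)\le2W(t)$.

Fix $x_0\in E$. If $r\ge|x-x_0|/4$, then $M(x+i|x-x_0|)\le4W(x)$, and so $W(x)\le2W(x_0)$. Otherwise $|x-x_0|\le2|z-x_0|$ for $z$ in the rectangle, and
$$
W(x)\le W(x_0)+M(x_0+i|x-x_0|)\le CM(i\br z).
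$$
In both cases $u_x(z)\le CM(i\br z)$. The upper regularization $u$ of $\sup_xu_x$ differs from this supremum only on a polar set. Thus $W\le u$ on $E$, $u\le2W$ $\omega$-almost everywhere, and $u\in S_E$ by Lemma \ref{krein}.
\end{proof}

\section{Long families of intervals. The proof of Theorem \ref{dens}}
\label{proof3}

Let $E$ be uniformly perfect. By \cite{Po}, the capacity of $E\cap D(x,r)$ is at least $cr$ for $x\in E$. The usual iteration of the maximum principle, with \eqref{carl}, gives $\gamma>0$ such that
\begin{equation}
\label{hold}
M(x+i\theta r)\le C\theta^\gamma M(x+ir),\qquad x\in E,\ 0<\theta<1 .
\end{equation}
Taking $r=\br x$, we see that $E$ is tempered.

The mean of $M$ over $|z-x|=r$ equals $\int_0^rm(D(x,t))\,dt/t$ and is comparable to $M(x+ir)$. Hence \eqref{hold} implies, for $B=D(x,r)$ with $x\in E$,
\begin{equation}
\label{mB}
m(B)\asymp m(2B)\asymp M(x+ir)\asymp\|\nabla M\|_{L^2(B)} .
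\end{equation}
The upper bound for the gradient is Caccioppoli's inequality. The lower bound follows by testing $\Delta M$ on a bump function.

In \eqref{HM} we have $H(iR/16)\asymp1$. Here the lower bound comes from the half-plane and the upper bound from the capacity estimate. Thus $G(iR)M(iR)\asymp1$ for large $R$, and
\begin{equation}
\label{phim}
\vf(R)\asymp\big(1+m([-R,R])\big)^{-2}.
\end{equation}
Let $\lambda$ denote the counting measure of $\Lambda$.

\subsection{Existence for $h>d_E(\Lambda)$}

Fix $d_E(\Lambda)<a<a'<h$ and a small $\eta>0$. Call a disc $B=D(x,r)$, with $x\in E$ and $r\le|x|/2$, {\it heavy} if it contains an interval $I$ such that
$$
\lambda(I)\ge a\,m(I)+\eta\,m(B).
$$
Enlarging $I$ inside $B$, we get an interval $I'$ with $\lambda(I')\ge a\,m(I')$ and $m(I')\ge\min(1,\eta/a)\,m(B)$. Disjoint intervals of this kind cannot form a long family. So, by \eqref{phim},
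\begin{equation}
\label{heavy}
\sum\vf(x_j)\,m(D(x_j,r_j))^2<\infty\quad\text{for disjoint heavy discs }D(x_j,r_j).
\end{equation}
In particular, there is $R_0\ge10$ such that $r\le|x|/100$ for all heavy discs with $|x|\ge R_0$. Otherwise we could choose disjoint heavy discs for which the terms in \eqref{heavy} are bounded below.

\begin{lem}
\label{part}
There are discs $B_k$, centered at distinct points $x_k\in\Lambda$ with $|x_k|\ge R_0$, of radii at most $|x_k|/40$, and Lipschitz functions $\psi_k\ge0$ supported in $B_k$, such that
\begin{itemize}
\item[1)] the discs $2B_k$ have bounded overlap, and $\sum_k\vf(x_k)m(B_k)^2<\infty$;
\item[2)] $\sum\psi_k\le1$, with equality on $\Lambda\setminus D_{R_0}$;
\item[3)] $|\nabla\psi_k|\le C/\operatorname{diam}B_k$ and $\int\psi_k\,dm\asymp m(B_k)$;
\item[4)] $\int\psi_k\,d\lambda\le(a+C\eta)\int\psi_k\,dm$.
\end{itemize}
The constants depend only on $E$.
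\end{lem}

\begin{proof}
Put $\varrho(z)=\sup\,(r-|z-x|/10)^+$, the supremum being taken over heavy discs $D(x,r)$ with $|x|\ge R_0$. This function is $\frac1{10}$-Lipschitz, and $\varrho(z)\le|z|/90$. It is positive on $\Lambda\setminus D_{R_0}$, since small discs around these points are heavy.

Choose a maximal set $\{x_k\}\subset\Lambda\setminus D_{R_0}$ for which the discs $D(x_k,\varrho_k/4)$, $\varrho_k=\varrho(x_k)$, are disjoint. The discs $D(x_k,\varrho_k)$ then cover $\Lambda\setminus D_{R_0}$. Put $B_k=D(x_k,2\varrho_k)$. As $\varrho\asymp\varrho_k$ on $2B_k$, the discs $2B_k$ have bounded overlap. Let $\chi_k$ be a standard bump in $B_k$ equal to $1$ on $D(x_k,\varrho_k)$, and put $\psi_k=\chi_k/\max(1,\sum_j\chi_j)$. This gives 2) and 3).

The disc $B_k$ is not heavy, for otherwise $\varrho(x_k)\ge2\varrho_k$. So $\lambda(I)\le a\,m(I)+\eta\,m(B_k)$ for every component $I$ of $\{\psi_k>t\}\cap\R$. Sum over the components and integrate in $t$. The integral of the number of components is half the variation of $\psi_k$ on $\R$, which is bounded. This proves 4).

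By the definition of $\varrho$, each $B_k$ lies in $14U_k$ for some heavy disc $U_k$ with center outside $D_{R_0}$. Group the $U_k$ by the dyadic annulus containing the center. Each group is finite, and we apply Vitali's covering lemma to it. The selected discs $U$ form two disjoint families, according to the parity of the annulus. Each $B_k$ lies in some $50U$, and $\vf$ is comparable to a constant on $50U$. By bounded overlap and \eqref{mB},
$$
\sum_{B_k\subset50U}m(B_k)^2\le Cm(U)^2.
$$
Now 1) follows from \eqref{heavy}.
\end{proof}

Let $\nu$ be a symmetric Jensen measure, and let $g,\wt g,K,Y$ be as in Lemma \ref{cut}. Note that $g=\wt g$ on $E$. Denote by $c_k$ the area mean of $\wt g$ over $2B_k$, and put $e_k=\|\nabla\wt g\|_{L^2(2B_k)}$.

The function $\wt g+KG=\max(g,KG)$ is subharmonic in $2B_k$, and $G\le C\vf(x_k)m(B_k)$ there. The mean value inequality and Poincar\'e's inequality give
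$$
g\le c_k+Ce_k+CK\vf(x_k)m(B_k)\quad\text{on }B_k .
$$
On the other hand, by Poincar\'e's inequality and \eqref{mB},
$$
\Big|\int\psi_k(g-c_k)\,dm\Big|=\frac1{2\pi}\Big|\int\nabla\big(\psi_k(\wt g-c_k)\big)\cdot\nabla M\,dA\Big|\le Ce_k\,m(B_k).
$$
Together with 4) these estimates yield
$$
\int\psi_kg\,d\lambda\le(a+C\eta)\Big(\int\psi_kg\,dm+Ce_km(B_k)+CK\vf(x_k)m(B_k)^2\Big).
$$

We sum over $k\ge k_0$. Put $\Sigma=\sum_{k\ge k_0}\vf(x_k)m(B_k)^2$, and let $\lambda'$ count the points of $\Lambda$ outside $D_{R_0}\cup\bigcup_{k<k_0}B_k$. Lemma \ref{cut} gives $\sum e_k^2/\vf(x_k)\le CY^2$. Hence
$$
\int g\,d\lambda'\le(a+C\eta)\big(1+C\sqrt\Sigma+C\Sigma\big)Y\le a'Y,
$$
if first $\eta$ is chosen small and then $k_0$ large. These choices do not depend on $\nu$.

Let $f_0$ be a real entire function whose zero counting measure is $\lambda'$. By \eqref{pj},
$$
\int(a'M-\log|f_0|)\,d\nu\ge-\log|f_0(i)|.
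$$
Lemma \ref{dual} gives a subharmonic $v$ with $v(i)>-\infty$ and $v+\log|f_0|\le a'M$. Let $Q$ be a polynomial whose zeros are the finitely many omitted points. Add to $v$ a multiplier for $(n_0+\deg Q)\log\br z$ from Theorem \ref{mult}, and subtract a constant. We get
$$
v+\log|Qf_0|\le hM-n_0\log\br z.
$$
By Lemma \ref{atom}, a constant multiple of $Qf_0F$, with $F$ from \eqref{ot}, is the required function.

\subsection{Uniqueness for $h<d_E(\Lambda)$}

Suppose that a nonzero $f\in B_E(h)$ vanishes on $\Lambda$. Let $h<b<d$, and let $I_n$ be disjoint bounded intervals with $\lambda(I_n)\ge d\,m(I_n)>0$. We must show that this family is not long.

Add a multiplier from Theorem \ref{mult} to $\log|f|$, subtract a constant, and average with the reflection. We get a symmetric subharmonic $u\le bM$ with $\Delta u\ge2\pi\lambda$. Adding a nonnegative multiple of $M$ to $u$, we may assume that
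$$
p=bM-u\ge0
$$
majorizes no positive multiple of $M$. So \eqref{small} holds.

\begin{lem}
\label{disc}
There are $\kappa\in(0,b)$ and discs $B_n$, centered at points $x_n\in E\cap\overline{I_n}$, such that $m(B_n)\asymp m(I_n)$ and $p\ge\kappa M$ in $B_n$. The constants do not depend on $n$.
\end{lem}

\begin{proof}
Let $I=I_n$, and let $\theta>0$ be small. For $x\in E\cap\bar I$ define $r(x)$ by $M(x+ir(x))=\theta m(I)$. From the discs $D(x,r(x))$ choose a minimal finite cover $U_1,\dots,U_l$ of $E\cap\bar I$. It has multiplicity at most two on $\R$, and $m(U_j)\asymp m(2U_j)\asymp\theta m(I)$. The set $\R\cap\bigcup2U_j$ is covered by $\bar I$ and two of the discs $2U_j$. Hence its measure is at most $(1+C\theta)m(I)$, and $l\le C/\theta$.

Let $\chi_j$ be a smooth standard bump in $2U_j$ equal to $1$ on $U_j$, and put $\psi=1-\prod(1-\chi_j)$. Then $|\Delta\psi|\le Cl\sum_j\mathbf 1_{2U_j}/\area(U_j)$. Let $A$ be the largest of the means of $p$ over the discs $2U_j$. We get
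$$
d\,m(I)\le\frac1{2\pi}\int\psi\,\Delta u=b\int\psi\,dm-\frac1{2\pi}\int p\,\Delta\psi\,dA\le b(1+C\theta)m(I)+C_\theta A .
$$
Fix $\theta$ with $b(1+C\theta)<d$. Then $A\ge c\,m(I)$. Take for $B_n$ the disc $2U_j$ on which $A$ is attained, and apply \eqref{cmp}.
\end{proof}

Consider the function
$$
w=\max\big(u,(b-\tfrac\kappa2)M\big)-\max\big(u,(b-\kappa)M\big)=\big(\min(p,\kappa M)-\tfrac\kappa2M\big)^+ .
$$
It belongs to $\cD$, satisfies $0\le w\le\kappa M/2$, and equals $\kappa M/2$ on every $B_n$. Also $\Delta w\ge-\sigma$, where $\sigma=\Delta\max(u,(b-\kappa)M)$. In $\Omega$ we have $\sigma=-\Delta\min(p,\kappa M)$, so $\int_\Omega G\,d\sigma\le2\pi\kappa$. Since $\vf w\le CG$, the integral $\int\vf w\,d\sigma$ is finite.

By \eqref{area} and \eqref{small}, the area of $\{w>0\}\cap D_R$ is $o(R^2)$. Lemma \ref{energy}, with $\rho(t)=\vf(\max(t,R_1))$ and $R_1$ large, gives
\begin{equation}
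\label{fin}
\int\vf|\nabla w|^2dA<\infty .
\end{equation}
The same area estimate shows that the radius of $B_n$ is at most $|x_n|/10+C$. Thus $\vf\asymp\vf(x_n)$ on $3B_n$.

Take finitely many of the $B_n$, and select disjoint discs $B$ among them such that each $B_n$ lies in some $3B$. If $B_n\subset3B$, then $I_n$ meets $3B$ and $m(I_n)\le Cm(B)$. The intervals are disjoint, so all but at most two of them lie in $3B$. Hence $\sum_{B_n\subset3B}m(I_n)\le Cm(B)$. By \eqref{mB},
$$
\sum_{B_n\subset3B}\vf(x_n)m(I_n)^2\le C\int_B\vf|\nabla M|^2dA\le C\int_B\vf|\nabla w|^2dA .
$$
Summing over $B$ and using \eqref{fin}, we get $\sum_n\vf(x_n)m(I_n)^2<\infty$. Since $x_n\in I_n^*$, \eqref{phim} shows that the family is not long. Theorem \ref{dens} is proved.\qed

\section{Mean type grades the chain. The proof of Theorem \ref{grad}}
\label{chain}

In this section $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\mu)$. We put $n_1=n_0+N(N+1)$, where $n_0=N+3$ as before. The measure $\mu$ may be singular with respect to $\omega$, so it is not clear at first that the norm controls a function from $B_E(h)$. This is where the multiplier theorem is needed.

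\begin{lem}
\label{upper}
If $h\ge0$ and $f\in\cH_h$, then $|f(z)|\le C_h\|f\|\br z^{n_1}e^{hM(z)}$.
\end{lem}

\begin{proof}
First let $f\in B_E(b)$ be such that $A=\sup_E|f(x)|\br x^{-n_1}$ is finite and positive. By Lemma \ref{krein} and \eqref{log},
\begin{equation}
\label{pl}
|f(z)|\le CA\br z^{n_1}e^{bM(z)} .
\end{equation}
Choose $x\in E$ with $|f(x)|\ge A\br x^{n_1}/2$. By \eqref{pl}, \eqref{temp} and \eqref{carl}, $|f|\le C_b|f(x)|$ in $D(x,\br x^{-N})$. So $|f|\ge|f(x)|/2$ in $D(x,c_b\br x^{-N})$. By \eqref{low}, the $\mu$-measure of this disc is at least $c_b'\br x^{-N(N+1)}$. Hence
\begin{equation}
\label{AA}
A\le C_b\big\|f\br\cdot^{-n_0}\big\| .
\end{equation}

It remains to show that $A<\infty$ for every nonzero $f\in\cH_h$. Let $v_j$ be given by Theorem \ref{mult} for $u=\log|f|$ and $\e=1/j$, and let $F_j$ be given by \eqref{ot} with $z_0=i$. By Lemma \ref{atom},
$$
|F_j(i)|\ge1,\qquad|F_j|\le C\br z^{n_0}e^{M/j},\qquad|fF_j|\le C_j\br z^{n_0}e^{(h+1)M},
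$$
with $C$ independent of $j$. So \eqref{AA} applies to $fF_j$ and gives $|fF_j|\le C_h\|f\|\br x^{n_1}$ on $E$. A subsequence of $F_j$ converges to a nonzero polynomial $F$, and the same bound holds for $fF$. Thus $A<\infty$.
\end{proof}

\begin{lem}
\label{lower}
Let $h>0$, $h/2\le h'\le h$, $z_0\in\C$. There is an entire function $F$ such that
$$
|F(z_0)|\ge c_h\br{z_0}^{-n_0-3}e^{h'M(z_0)},\qquad|F(z)|\le\br z^{-1}e^{h'M(z)},\quad z\in\C.
$$
\end{lem}

\begin{proof}
As $m(\R)=\infty$, there is a compactly supported measure $0\le\sigma\le hm/2$ of mass $n_0+1$. Its potential $V(z)=\int\log|z-t|\,d\sigma(t)$ is locally bounded, because $M$ is. So $V=(n_0+1)\log\br z+O(1)$. Apply \eqref{ot} and Lemma \ref{atom} to the subharmonic function $v=h'M-V$, with $s$ constant, and divide the result by $C_h\br{z_0}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}]
1) By Lemma \ref{upper}, $\cH_h$ is complete and has continuous point evaluations. It is invariant under $f\mapsto f^\#$. It is invariant under $R_w$ because $|R_wf|\le C(1+|f|)/\br z$. These properties pass to $\cH_{h-}$. The functions from Lemma \ref{lower} lie in $\cH_{h'}$ and have bounded norms. Letting $h'\uparrow h$, we get the lower bound in \eqref{ker} for $\cK_{h-}$, and hence for $\cK_h$. The upper bound is Lemma \ref{upper}. We may take $n=2n_1+6$.

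2) No member of the chain contains all the $\cH_h$. Indeed, Lemma \ref{lower} gives a nonconstant $F\in\cH_1$ with $|F|\le1$ on $E$. Its powers $F^j\in\cH_j$ have bounded norms, and they are unbounded at any point where $|F|>1$.

By the ordering theorem, $h=\inf\{h'>0:\cH\subset\cH_{h'}\}$ is therefore finite, and $\cH_{h'}\subset\cH$ for $0<h'<h$. Also $\cH\subset\bigcap_{h'>h}\cH_{h'}=\cH_h$. Uniqueness of $h$ follows from \eqref{ker}.

3) By Lemma \ref{upper}, $\cH_0$ consists of polynomials of degree at most $n_1$. Let $h>0$ and $e\in\cH_h\ominus\cH_{h-}$. Put
$$
Q(z)=\int\frac{\overline{e(x)}\,d\mu(x)}{x-z}\,.
$$
For $f\in\cH_h$ the function $\Psi_f(z)=(R_zf,e)$ is entire, and off the real line
\begin{equation}
\label{Psi}
\Psi_f(z)=\int\frac{f\bar e\,d\mu}{x-z}-f(z)Q(z).
\end{equation}
If $f\in\cH_{h-}$, then $\Psi_f=0$. Taking $f=\cK_{h-}(\cdot,z)$, we get
$$
|Q(z)|\le\frac{\|e\|}{|\Im z|\,\cK_{h-}(z,z)^{1/2}}\,.
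$$
For arbitrary $f\in\cH_h$ the exponential factors from \eqref{ker} now cancel in \eqref{Psi}, and $|\Psi_f(z)|\le C\br z^n/|\Im z|$. Averaging $\log|\Psi_f|$ over $D(z,|z|)$, we see that $\Psi_f$ is a polynomial of degree less than $n$.

The operator $R_0$ is bounded on $\cH_h$ by the closed graph theorem, and $R_z=\sum_{j\ge0}z^jR_0^{j+1}$ for small $z$. Thus $(R_0^{n+1}f,e)=0$ for all $f\in\cH_h$, that is,
$$
\cH_h\ominus\cH_{h-}\subset\ker(R_0^*)^{n+1}.
$$
The range of $R_0$ contains the domain of multiplication by $z$. In any de Branges space the orthogonal complement of this domain has dimension at most one \cite[Theorem 29]{dB}. So $\dim\ker R_0^*\le1$, and $\dim\ker(R_0^*)^{n+1}\le n+1$.

Finally, the spaces $\cH_h\ominus\cH_{h-}$ are mutually orthogonal in the separable space $L^2(\mu)$. So only countably many of them are nonzero.
\end{proof}

\begin{cor}
Let $E$ be uniformly perfect, let $\mu$ satisfy \eqref{low}, and let $\Lambda\subset E$ consist of distinct points. The kernels $\cK_h(\cdot,t)$, $t\in\Lambda$, are complete in $\cH_h$ if $0<h<d_E(\Lambda)$, and incomplete if $h>d_E(\Lambda)$.
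\end{cor}

\begin{proof}
This is Theorem \ref{dens}. To get a function in $L^2(\mu)$ in the second case, add one point to $\Lambda$ and divide by the corresponding linear factor.
\end{proof}

\noindent{\bf Remark.} The bound in 3) cannot be replaced by zero. Take the canonical system whose Hamiltonian is the identity matrix except on $[1,2]$, where it is a constant matrix of rank one. The transfer matrix over $[0,2]$ has determinant one and norm $O(\br x)$ on $\R$. So the spectral measure has density at least $c\br x^{-2}$, and Theorem \ref{grad} applies with $E=\R$. Here $\cH_1\ne\cH_{1-}$. Nor can the lower bound on $\mu$ be omitted: for $d\mu=e^{-\sqrt{|x|}}dx$ the space $\cH_0$ contains all polynomials.

\section{Degree becomes mean type. The Cantor measure}
\label{poly}

Let $\mu_0$ be a measure with compact support $E_0\subset\R$. We assume that it is Ahlfors regular: for some $\alpha\in(0,1]$,
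$$
\mu_0((x-r,x+r))\asymp r^\alpha,\qquad x\in E_0,\ 0<r\le1.
$$
Let $K_d(z,w)$ be the reproducing kernel of polynomials of degree at most $d$ in $L^2(\mu_0)$. Let $G_0$ be Green's function of $\overline\C\setminus E_0$ with pole at infinity.

Take any $\xi_k\in E_0$ and $r_k\to0$. After passing to a subsequence, the measures $\mu_k(A)=r_k^{-\alpha}\mu_0(\xi_k+r_kA)$ converge vaguely to a measure $\mu$. It is Ahlfors regular on all scales. So $E=\supp\mu$ is uniformly perfect, and Theorem \ref{grad} applies to $\mu$.

\begin{thm}
\label{cd}
Let $\mu_k\to\mu$ as above, and let the integers $d_k$ satisfy
$$
d_k\,G_0(\xi_k+ir_k)\to h\in(0,\infty).
$$
If $\cH_h=\cH_{h-}$, which is the case for all but countably many $h$, then
$$
r_k^\alpha K_{d_k}(\xi_k+r_kz,\xi_k+r_kw)\to\cK_h(z,w)
$$
locally uniformly in $\C^2$. For arbitrary $h$ and $w=z$, all limit points of the left side lie between $\cK_{h-}(z,z)$ and $\cK_h(z,z)$.
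\end{thm}

\begin{proof}
The left side is the reproducing kernel of the space $\mathcal P_k$ of polynomials of degree at most $d_k$ in $L^2(\mu_k)$. We denote the norm of this space by $\|\cdot\|_k$. It suffices to prove the claims along a subsequence of any given subsequence.

Put $E_k=\supp\mu_k$ and $M_k(z)=d_kG_0(\xi_k+r_kz)$. Then $M_k(i)\to h$, and $M_k\le C\br z$ by \eqref{carl}. The sets $E_k$ contain $0$ and are uniformly perfect, with a common constant, on scales up to their diameters. So \eqref{hold} holds for $M_k$ on these scales, uniformly in $k$. Consequently the $M_k$ are locally equicontinuous, and $M_k$, $\mu_k$ satisfy \eqref{temp}, \eqref{low} with common constants. Since $E_k\to E$ locally in the Hausdorff metric, every limit of $M_k$ is symmetric, positive and harmonic in $\Omega$, and zero on $E$. Thus $M_k\to hM$ locally uniformly.

The first part of the proof of Lemma \ref{upper} gives
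\begin{equation}
\label{pk}
|p(z)|\le C\|p\|_k\br z^{n_1}e^{M_k(z)},\qquad p\in\mathcal P_k .
\end{equation}
Here \eqref{pl} is the maximum principle for $\log|p|-M_k$ in $\overline\C\setminus E_k$. The constant in the last inequality of \eqref{log} is uniform, because the capacities of $E_k\cap[-1,1]$ are bounded below. By \eqref{pk}, every sequence $p_k\in\mathcal P_k$ with $\|p_k\|_k\le1$ has a subsequence converging locally uniformly to some $f\in\cH_h$ with $\|f\|\le1$. This proves the upper bound for the limit points.

Let $\cL$ be the set of $f\in\cH_h$ for which there are $p_k\in\mathcal P_k$ with $p_k\to f$ locally uniformly and $\|p_k\|_k\to\|f\|$. Given the first condition, the second is equivalent to
\begin{equation}
\label{tight}
\lim_{R\to\infty}\limsup_{k\to\infty}\int_{|x|>R}|p_k|^2d\mu_k=0 .
\end{equation}
So $\cL$ is a linear space, and it is closed by a diagonal argument. It is invariant under $f\mapsto f^\#$ and $R_w$, since $\int_{|x|>R}x^{-2}d\mu_k\le CR^{\alpha-2}$.

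The proof of Lemma \ref{lower} works for $M_k$ in place of $h'M$, with constants independent of $k$. Indeed, the measures $\sigma_k\le\Delta M_k/2\pi$ of mass $n_0+1$ can be taken in a fixed interval, and they satisfy $\sigma_k(D(x,r))\le Cr^\gamma$. The resulting functions are bounded by $\br z^{-1}e^{M_k}$. Hence they belong to $\mathcal P_k$ and satisfy \eqref{tight}.

Do this for $z_0=ij$, $j=1,2,\dots$, and pass to a diagonal subsequence in $k$. Along it, $\cL$ contains functions $F_j$ with
$$
\|F_j\|\le C,\qquad |F_j(ij)|\ge c\,j^{-n_0-3}e^{hM(ij)}.
$$
Thus $\cL$ is a member of the chain, and by \eqref{ker} it lies in no $\cH_{h'}$ with $h'<h$. By Theorem \ref{grad}, $\cL\supset\cH_{h-}$. This proves the lower bound for the limit points.

Suppose now that $\cH_{h-}=\cH_h$, so that $\cL=\cH_h$. Let $q\in\cH_h$ be a limit point of the reproducing kernels of $\mathcal P_k$ at $w$. By \eqref{tight} we may pass to the limit in the reproducing formula. We get $(f,q)=f(w)$ for all $f\in\cH_h$, so $q=\cK_h(\cdot,w)$. The convergence is locally uniform in both variables by \eqref{pk}.
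\end{proof}

\noindent{\bf Example.} Let $\mu_0$ be the middle third Cantor measure, $\xi_k=0$ and $r_k=3^{-k}$. Then $E=\bigcup_k3^kE_0$, and $\mu$ is the self-similar extension of $\mu_0$. By uniqueness of the Martin function, $M(3z)=\varkappa M(z)$ for some $\varkappa>1$. Hence
$$
\cK_{\varkappa h}(z,w)=2\,\cK_h(3z,3w).
$$
Since $E\subset\R_+$, we have $M(z)=O(|z|^{1/2})$. So every member of the chain has exponential type zero, while the mean type takes all positive values.

By Lemma \ref{bhp}, $G_0(i3^{-k})\asymp M(i3^{-k})=\varkappa^{-k}$. Theorem \ref{cd} gives
$$
K_d(0,0)\asymp d^{\,\log2/\log\varkappa}.
$$
More precisely, $2^{-k}K_{d_k}(0,0)\to\cK_h(0,0)$ whenever $d_kG_0(i3^{-k})\to h>0$ and $h$ is outside a countable set. We do not know whether this exceptional set is empty for the Cantor measure.

\begin{thebibliography}{EKLY}

\bibitem[An]{An}{A. Ancona,} {\em Une propri\'et\'e de la compactification de Martin d'un domaine euclidien}, Ann. Inst. Fourier {\bf 29} (1979), no. 4, pp. 71--90.

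\bibitem[BB]{BB}{Yu. Belov, A. Borichev,} {\em On the chain structure in the de Branges spaces}, arXiv:2112.03412.

\bibitem[Be]{Be}{M. Benedicks,} {\em Positive harmonic functions vanishing on the boundary of certain domains in $\R^n$}, Ark. Mat. {\bf 18} (1980), pp. 53--72.

\bibitem[BLY]{BLY}{R. Bessonov, M. Luki\'c, P. Yuditskii,} {\em Reflectionless canonical systems, II. Almost periodicity and character-automorphic Fourier transforms}, Adv. Math. {\bf 444} (2024).

\bibitem[BM1]{BM1}{A. Beurling, P. Malliavin,} {\em On Fourier transforms of measures with compact support}, Acta Math. {\bf 107} (1962), pp. 291--309.

\bibitem[BM2]{BM2}{A. Beurling, P. Malliavin,} {\em On the closure of characters and the zeros of entire functions}, Acta Math. {\bf 118} (1967), pp. 79--93.

\bibitem[dB]{dB}{L. de Branges,} Hilbert Spaces of Entire Functions. Prentice-Hall, Englewood Cliffs, N. J., 1968.

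\bibitem[Co]{Co}{A. Cohen,} {\em Fractal uncertainty in higher dimensions}, Ann. of Math. {\bf 202} (2025).

\bibitem[Ed]{Ed}{D. A. Edwards,} {\em Choquet boundary theory for certain spaces of lower semicontinuous functions}, Function Algebras, Scott-Foresman, Chicago, 1966, pp. 300--309.

\bibitem[EKLY]{EKLY}{B. Eichinger, A. Kheifets, M. Luki\'c, P. Yuditskii,} {\em New universality classes associated to fractals}, arXiv:2607.28379.

\bibitem[EYu]{EYu}{A. Eremenko, P. Yuditskii,} {\em Comb functions}, Contemp. Math. {\bf 578} (2012), pp. 99--118.

\bibitem[Kh]{Kh}{B. N. Khabibullin,} {\em Nonconstructive proofs of the Beurling--Malliavin theorem on the radius of completeness, and nonuniqueness theorems for entire functions}, Russian Acad. Sci. Izv. Math. {\bf 45} (1995), pp. 125--149.

\bibitem[Ko]{Ko}{P. Koosis,} {\em Harmonic estimation in certain slit regions and a theorem of Beurling and Malliavin}, Acta Math. {\bf 142} (1979), pp. 275--304.

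\bibitem[MP]{MP}{N. Makarov, A. Poltoratski,} {\em Beurling--Malliavin theory for Toeplitz kernels}, Invent. Math. {\bf 180} (2010), pp. 443--480.

\bibitem[Oh]{Oh}{T. Ohsawa,} {\em On the extension of $L^2$ holomorphic functions II}, Publ. Res. Inst. Math. Sci. {\bf 24} (1988), pp. 265--275.

\bibitem[Po]{Po}{Ch. Pommerenke,} {\em Uniformly perfect sets and the Poincar\'e metric}, Arch. Math. {\bf 32} (1979), pp. 192--199.

\bibitem[VY]{VY}{A. Volberg, P. Yuditskii,} {\em Mean type of functions of bounded characteristic and Martin functions in Denjoy domains}, Adv. Math. {\bf 290} (2016), pp. 860--887; arXiv:1406.7737.

\bibitem[Yu]{Yu}{P. Yuditskii,} {\em A special case of de Branges' theorem on the inverse monodromy problem}, Integral Equations Operator Theory {\bf 39} (2001), pp. 229--252.

\end{thebibliography}
\end{document}
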